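\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathcal F}
\newcommand{\Wa}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\pf}{\noindent\textit{Proof: }}
\newcommand{\rem}{\noindent\textit{Remark: }}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{Measure equivalence rigidity for lattices\\ of two-dimensional affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Résumé}\end{center}
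On détermine les groupes dénombrables mesurablement équivalents à un réseau d'un immeuble affine épais, localement fini, irréductible et de dimension deux : à un noyau fini près, ce sont les réseaux du même immeuble. Le résultat couvre les immeubles exotiques des trois types, et les réseaux ne sont pas supposés uniformes.

\begin{center}\textbf{Abstract}\end{center}
We prove that every measure equivalence coupling between lattices of two thick, locally finite affine buildings of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$ maps equivariantly onto a set of isomorphisms between the buildings. It follows that a countable group is measure equivalent to such a lattice if and only if it is, modulo a finite kernel, a lattice of the same building. The buildings may be exotic and the lattices may be non-uniform. The proof rebuilds the isomorphism from the trees which form the fa\c cades of the polygonal compactification.

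\tableofcontents

\section{Introduction}

This article determines the measure equivalence class of a lattice of an irreducible two-dimensional affine building. No algebraic group is assumed to act. Dimension two is where this matters, since it is the only dimension greater than one in which irreducible buildings can be exotic, that is, not of Bruhat--Tits type.

Here is the result. Let $X$ and $Y$ be thick, locally finite buildings, each of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$, and let $\Gamma$ and $\Lambda$ be lattices of $X$ and $Y$. Every coupling of $\Gamma$ and $\Lambda$ has a unique equivariant map to the space of isomorphisms from $X$ to $Y$ (Theorem \ref{th:main}). In particular $X$ and $Y$ are isomorphic if the lattices are measure equivalent. Furthermore, an arbitrary countable group is measure equivalent to $\Gamma$ exactly when it maps with finite kernel onto a lattice of $X$ (Theorem \ref{th:class}). If $\Aut(X)$ is discrete, such a group is therefore virtually isomorphic to $\Gamma$.

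The model for these statements is Furman's theorem on lattices in higher rank Lie groups \cite{Fu1}, which rests on Zimmer's cocycle superrigidity \cite{Zi}. Rigidity of this kind is also known for mapping class groups \cite{Ki} and for $\mathrm{Out}(F_N)$ \cite{GH}, among others. Zimmer's theorem does not apply to exotic buildings, whose higher rank properties have had to be established one at a time. Quasi-isometric rigidity is in \cite{KL,KW}, non-linearity in type $\tilde A_2$ in \cite{BCL}, property (T) in \cite{Op}, and the normal subgroup theorem in \cite{BFL,LW}; see also \cite{LLV}. Cocycles with targets of hyperbolic type are treated in \cite{De}. As far as we know, measure equivalence rigidity was open for exotic buildings of each of the three types.

We work with the boundary constructed by Charignon \cite{Ch}. It is made of cones, two of which are identified when they eventually merge, and it is a union of buildings of lower dimension, the fa\c cades. Its definition involves no group. In dimension two the non-trivial fa\c cades are trees, and they take over the role of the Levi subgroups in the classical proofs. Translation towards a vertex at infinity is ergodic, and yet it does not move the corresponding fa\c cade. Every numerical invariant of a configuration in that tree is therefore constant. This turns a measurable map between the ends of two fa\c cades into a homothety, and these homotheties fit together.

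Several ingredients come from elsewhere. The measure on marked apartments and the ergodicity of singular translations are due, in type $\tilde A_2$, to Bader, Caprace and L\'ecureux \cite{BCL}; see \cite{BFL,LW} for further developments. We give a short proof of the version we need. Playing amenability against a barycentre of three boundary points is an idea of Adams \cite{Ad}. Recovering a building from its trees at infinity goes back to Tits \cite{Ti}. The passage from self-couplings to arbitrary groups is Furman's argument \cite{Fu1,BFS}.

Section \ref{s:data} fixes the data. Section \ref{s:general} concerns a single building and contains the ergodic theory. Section \ref{s:infinity} associates with a coupling a map between the buildings at infinity. Section \ref{s:iso} extends it to the fa\c cades and then to the buildings themselves. Uniqueness is checked in Section \ref{s:unique}, and Section \ref{s:class} describes the measure equivalence class.

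\section{The initial data}\label{s:data}

\subsection{Conventions, notations}

A \emph{building} is always thick, locally finite, and of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. It carries its CAT(0) metric and its complete system of apartments. Its triangles are called \emph{alcoves}. The group $\Aut(X)$ of simplicial automorphisms acts by isometries, and the type-preserving ones form a normal subgroup of finite index. The boundary $\partial X$ is a generalised $m$-gon, with $m=m_X\in\{3,4,6\}$. The word \emph{chamber} is reserved for its edges. General references are \cite{Ro,We,BH}.

Let $\Sigma$ be the model apartment, $o$ a special vertex, $W$ the affine Weyl group and $A$ its group of translations. We write $t_a$ for the translation by $a\in A$. The $2m$ vertices of $\partial\Sigma$ are viewed as unit vectors. Each of them is the direction of some element of $A$ and of a family of equally spaced walls.

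A \emph{half-plane} is closed and bounded by a wall. A \emph{strip} is the region between two consecutive parallel walls. An \emph{enclosed set} is an intersection of half-planes which contains an alcove, and $\Cl(E)$ is the smallest enclosed set containing a given union of alcoves $E$. We write $\Wa(C)$ for the set of walls meeting the interior of $C$. If two enclosed sets have an alcove in common, then
\begin{equation}\label{eq:walls}
\Wa(\Cl(C\cup C'))=\Wa(C)\cup\Wa(C').
\end{equation}

An \emph{embedding} of an enclosed set is a type-preserving simplicial isometric map into $X$. Every embedding extends to $\Sigma$. The union of a half-apartment and of an alcove having an edge in its boundary wall lies in an apartment \cite[Section 4]{Ch}. For each wall $\ell$ of $\Sigma$ there is an integer $q_\ell\geq2$, depending only on the $W$-orbit of $\ell$, such that embeddings send the edges of $\ell$ to edges contained in $q_\ell+1$ alcoves.

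\subsection{Cones and fa\c cades}

We recall what the construction of \cite{Ch} gives in dimension two; see also \cite[Chapters 9, 10]{Ro}.

The classes of two-dimensional cones are the chambers of $\partial X$. Thus two sectors with the same chamber at infinity contain a common sector. Any two chambers lie in the boundary of an apartment.

Let $\zeta$ be a vertex of $\partial X$. Identify two rays pointing to $\zeta$ when they share a subray. The classes form the \emph{fa\c cade} $T_\zeta$. It is a locally finite tree, whose vertices correspond to walls and have valency at least $3$. Its ends are the chambers containing $\zeta$. Sending $x$ to the class of $[x,\zeta)$ defines a projection $p_\zeta:X\to T_\zeta$.

If $\zeta'$ is opposite $\zeta$, the union $P(\zeta,\zeta')$ of the lines joining them is closed and convex, and is isometric to $T_\zeta\times\R$. Its boundary consists of the half-circles from $\zeta$ to $\zeta'$. There is one for each end of $T_\zeta$, and their interiors are disjoint. The apartments containing $\zeta$ and $\zeta'$ at infinity correspond to the lines of $T_\zeta$.

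\subsection{Lattices and couplings}

\begin{defin}
A lattice of $X$ is a subgroup $\Gamma\leq\Aut(X)$ whose alcove stabilisers are finite and which satisfies
\[\covol(\Gamma):=\sum_{c}\frac1{|\Gamma_c|}<\infty,\]
the sum being taken over representatives of the orbits of alcoves.
\end{defin}

\begin{defin}
A coupling of two countable groups $\Gamma,\Lambda$ is a non-zero standard $\sigma$-finite measure space $(\Omega,\vol)$ with commuting measure-preserving actions of $\Gamma$ and $\Lambda$. Each action is required to be free and to have a fundamental domain of finite measure, denoted by $D_\Gamma$ and $D_\Lambda$ respectively. The groups are measure equivalent if they have a coupling.
\end{defin}

A lattice of $X$ is a lattice of the locally compact group $\Aut(X)$. This group, with its Haar measure, is therefore a coupling of any two lattices of $X$.

All maps and families below are measurable, and identities between them hold almost everywhere.

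\section{Some general results on marked apartments}\label{s:general}

\subsection{The measure}

Let $\F$ be the space of embeddings $f:\Sigma\to X$. The group $W$ acts on the right by composition, $f\mapsto fg$, and the type-preserving automorphisms of $X$ act on the left.

\begin{lem}\label{l:count}
An embedding of $\Cl(E)$ is determined by its restriction to $E$. If $C\subset C'$ are bounded enclosed sets, every embedding of $C$ has exactly $\prod_{\ell\in\Wa(C')\setminus\Wa(C)}q_\ell$ extensions to $C'$.
\end{lem}
\pf The set $\Cl(E)$ is obtained from $E$ by repeatedly adding minimal galleries. In $X$, a minimal gallery is determined by its type and its extremities. This gives the first assertion.

For the second, by induction we may assume that $C'=\Cl(C\cup c')$, where the alcove $c'\not\subset C$ is adjacent to an alcove $c\subset C$ across a wall $\ell$. Then $\ell$ is the only new wall. An extension is determined by the image of $c'$, for which there are $q_\ell$ candidates. Each of them occurs: extend the embedding to the half-plane bounded by $\ell$ which contains $C$, and take an apartment containing its image and the candidate.\eop

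There is thus a unique measure $M$ on $\F$ such that, for every bounded enclosed set $C$, the extensions of a given embedding of $C$ have total measure $\prod_{\ell\in\Wa(C)}q_\ell^{-1}$. It is invariant under both actions. Any two alcoves of $X$ lie in $f(\Sigma)$ for a set of $f$ of positive measure.

We consider functions $\psi(s,f)$ with values in a standard Borel space, where $s$ is a parameter in some $\sigma$-finite measure space. We say that $\psi$ is \emph{determined by $C$} if it is a function of $(s,f|_C)$.

\begin{prop}\label{p:markov}
Let $C,C'$ be enclosed sets with an alcove in common, such that $\Wa(C)\cap\Wa(C')=\Wa(C\cap C')$. A function determined by $C$ and by $C'$ is determined by $C\cap C'$.
\end{prop}
\pf It is enough to show that $f|_C$ and $f|_{C'}$ are conditionally independent given $f|_{C\cap C'}$. Take bounded enclosed sets $K\subset C$ and $K'\subset C'$ containing a common alcove. Every large enough bounded enclosed set $D\subset C\cap C'$ satisfies $\Wa(K)\cap\Wa(K')\subset\Wa(D)$.

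By \eqref{eq:walls} and Lemma \ref{l:count}, the number of extensions of an embedding of $D$ to $\Cl(K\cup K'\cup D)$ is then the product of the numbers of its extensions to $\Cl(K\cup D)$ and to $\Cl(K'\cup D)$. Restriction to these two sets is injective, hence bijective. So $f|_K$ and $f|_{K'}$ are independent given $f|_D$. Let $D$ increase to $C\cap C'$ and apply martingale convergence.\eop

\subsection{Functions determined by half-planes}

\begin{prop}\label{p:half}
\begin{enumerate}
\item A function determined by every half-plane containing an alcove $c$ is determined by $c$.
\item A function determined by every half-plane depends only on $s$.
\end{enumerate}
\end{prop}
\pf Number the $2m$ inner normals of half-planes cyclically, and let $H_j$ be the smallest half-plane containing $c$ with the $j$-th normal. Give a wall the index $j$ if its side containing $c$ has the $j$-th normal. Put $C_k=H_1\cap\dots\cap H_k$ for $k\leq m$.

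A wall of index in $\{1,\dots,k\}$ does not cut $C_k$. Every other wall does, because its normal is outside the convex cone spanned by the first $k$ normals. Likewise $\Wa(H_{k+1})$ consists of the walls of index different from $k+1$. So Proposition \ref{p:markov} applies to $C_k$ and $H_{k+1}$ for $k<m$, and the function is determined by $C_m$. In the same way it is determined by $H_{m+1}\cap\dots\cap H_{2m}$. No wall cuts both of these sets, and their intersection is $c$. This proves the first point.

In the second case the function can be written $\psi_c(s,f(c))$ for every $c$. Let $c'$ be adjacent to $c$. For almost every $s$ we have $\psi_c(s,d)=\psi_{c'}(s,d')$ whenever $d\neq d'$ are adjacent along an edge of the type of $c\cap c'$. Using a third alcove on that edge, we see that $\psi_c(s,\cdot)$ takes the same value on $d$ and $d'$. This holds for all three types of edges, so $\psi_c(s,\cdot)$ is constant.\eop

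\subsection{Lines in a fa\c cade}

Let $v$ be a vertex of $\partial\Sigma$. Number the walls parallel to $v$ by $\Z$, with $o$ on the wall $0$. An embedding $f$ projects them to the successive vertices of a line $f_v=(x_i)_{i\in\Z}$ in $T_{f(v)}$. This line is unchanged if $f$ is composed with a translation parallel to $v$.

For a vertex $x$ of a fa\c cade, let $\nu_x$ be the law of the end of a uniform non-backtracking path starting at $x$. These measures are equivalent to one another. The expression ``almost every line'' refers to the measure $\nu_x\otimes\nu_x$ on pairs of ends.

\begin{lem}\label{l:lines}
Let $S$ be a strip parallel to $v$. Given $f|_S$, the line $f_v$ is obtained by prolonging the corresponding edge in both directions by independent uniform non-backtracking steps.

Suppose that a property of $(s,f(v),f(-v),f_v)$ holds almost everywhere. Then, for almost every $(s,f)$, it remains true when $f_v$ is replaced by almost any line $(x'_i)$ with $x'_0$ at an even number of edges from $x_0$.
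\end{lem}
\pf The walls outside $\Wa(S)$ are exactly those parallel to $v$. Adding them one at a time in Lemma \ref{l:count}, and passing to the limit over bounded parts of the strips, gives the first assertion.

Take for $S$ the strip between the walls $0$ and $1$. For almost every $(s,f|_S)$, the property holds for almost every line through the corresponding edge. Now let $e$ be any edge of $T_{f(v)}$. Given $f|_S$, it has positive probability of being the edge of $f(gS)$, for some product $g$ of reflections in walls parallel to $v$. Such a $g$ preserves $M$, the vertices $\pm v$ and the parity of the numbering. So the same conclusion holds at each of the countably many edges $e$.\eop

\subsection{Ergodicity}

Let $\Gamma$ be a type-preserving lattice of $X$, acting on a standard probability space $B$ and preserving its measure. Fix an alcove $c$ of $\Sigma$, and put $\chi(f)=1/|\Gamma_{f(c)}|$ if $f(c)$ is one of the chosen orbit representatives, and $\chi(f)=0$ otherwise. Then $\sum_\gamma\chi(\gamma f)=1$. For a bounded $\Gamma$-invariant function $\psi$ on $B\times\F$, set
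\[\E\psi=\frac1{\covol(\Gamma)}\int\chi(f)\,\psi(s,f)\,ds\,dM(f).\]
The result is the same for any other $\chi\geq0$ whose translates sum to $1$. Hence $\E$ is a $W$-invariant probability measure on the $\sigma$-algebra of $\Gamma$-invariant sets. In particular, if a real invariant function satisfies $\psi(s,ft_a)\geq\psi(s,f)$ on a set invariant under $\Gamma$ and $t_a$, then equality holds there.

\begin{thm}\label{th:erg}
Let $a\in A\setminus\{0\}$. A $\Gamma$-invariant function on $B\times\F$ such that $\psi(s,ft_a)=\psi(s,f)$ depends only on $s$.
\end{thm}
\pf We may assume that $\psi$ is real and bounded. For a bounded enclosed set $K$, let $\psi_K$ be its conditional expectation given $(s,f|_K)$. This is a $\Gamma$-invariant function, and $\E|\psi-\psi_K|\to0$ as $K$ increases to $\Sigma$. By invariance,
\[\E|\psi-\psi_{K+na}|=\E|\psi-\psi_K|\qquad(n\in\Z).\]
A half-plane whose boundary is not parallel to $a$ contains $K+na$ for some $n$. So $\psi$ is determined by every such half-plane. If $a$ is parallel to no wall, Proposition \ref{p:half} finishes the proof.

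In general, let $\ell$ be a wall not parallel to $a$, let $r$ be the reflection in $\ell$, and let $S,S'$ be the strips on its two sides. Each strip is the intersection of two opposite half-planes, so Proposition \ref{p:markov} gives
\[\psi(s,f)=\psi_S(s,f|_S)=\psi_{S'}(s,f|_{S'}).\]
There are $q_\ell+1\geq3$ strips of $X$ along $f(\ell)$. Given the image of one of $S,S'$, the image of the other is uniform among the remaining ones. Therefore, for almost every $(s,f)$, the last equality holds for every ordered pair of distinct strips along $f(\ell)$. It follows that $\psi_S$ takes the same value on all of them, and $\psi(s,fr)=\psi(s,f)$.

As $m\geq3$, at least two directions of walls are not parallel to $a$. The reflections in these walls generate a group which contains a translation parallel to no wall. We are back in the first case.\eop

\subsection{Convex functions}

\begin{prop}\label{p:convex}
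A function on $X$ which is affine along geodesics is constant. If $(b_s)_{s\in B}$ is a family of continuous convex functions on $X$, equivariant up to additive constants, then almost every $b_s$ is constant.
\end{prop}
\pf Consider three half-apartments along a wall. The inner normal derivatives of an affine function have pairwise sums zero, so they vanish. The gradient of the function in an apartment is thus parallel to every wall, and is zero.

For $\sigma\in\Sigma$ and $a\in A$, the function $\psi=b_s(f(\sigma+a))-b_s(f(\sigma))$ is $\Gamma$-invariant. Convexity gives $\psi(s,ft_a)\geq\psi(s,f)$, so equality holds. Hence $b_s\circ f$ is affine on $\sigma+\R a$. Letting $\sigma$ run through a countable dense set and $a$ through $A$, we see that $b_s\circ f$ is affine on $\Sigma$ for almost every $(s,f)$. Every segment of $X$ lies in $f(\Sigma)$ for a set of $f$ of positive measure, so $b_s$ is affine.\eop

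\section{Construction of the map at infinity}\label{s:infinity}

\subsection{Preliminaries}

In this section and the next, $\Gamma$ and $\Lambda$ are type-preserving lattices of $X$ and $Y$, the space $\Omega$ is a coupling, and $m_X\geq m_Y$. The notations $\Sigma,W,A,\F$ refer to $X$.

The group $\Gamma\times\Lambda$ acts on $\Omega$, on $X$ and $\F$ through $\Gamma$, and on $Y$ through $\Lambda$. The words \emph{invariant} and \emph{equivariant} refer to these actions. Section \ref{s:general} applies to invariant functions on $\Omega\times\F$, with $B=\Lambda\backslash\Omega$.

By Theorem \ref{th:erg}, an invariant event which is preserved by a non-zero translation is a condition on $s$ alone. To prove that it is null, we may assume that it is conull, by replacing $\Omega$ with an invariant subset. We shall do so without further comment.

Convergence in probability and tightness refer to a fixed probability measure equivalent to $\vol\otimes M$. On invariant sets this measure is absolutely continuous with respect to $\E$. Consequently, if $\psi$ is a real invariant function, the sequence $(\psi(s,ft_{na}))_n$ is tight.

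\begin{lem}
There are equivariant families of maps $h_s:X\to Y$ and $h'_s:Y\to X$, for $s\in\Omega$, which are constant on open cells.
\end{lem}
\pf The fundamental domain $D_\Lambda$ provides a $\Lambda$-equivariant map $j:\Omega\to Y$. For a cell $\tau$ in a set of representatives of the $\Gamma$-orbits, let $h_s(\tau)$ be the circumcentre of the finite set $\{j(\gamma s):\gamma\in\Gamma_\tau\}$. Put $h_s(\gamma\tau)=h_{\gamma^{-1}s}(\tau)$. The definition of $h'$ is symmetric.\eop

These maps send bounded sets to finite sets.

\subsection{Limit measures}

The vertices of $\partial X$ of a given type carry the measure class of $f(v)$, where $v$ is any vertex of $\partial\Sigma$ of that type. Let $a_v$ be the shortest element of $A$ pointing to $v$.

\begin{prop}\label{p:limit}
There is an equivariant family $\mu(s,\zeta)$ of probability measures on $\partial Y$, defined for almost every $s$ and almost every vertex $\zeta$ of $\partial X$, with the following property. Put $\mu_v=\mu(s,f(v))$. Let $\pi(s,f)$ be an equivariant family of probability measures on the set of non-empty closed convex subsets of $Y$, such that $\pi(s,ft_{a_v})=\pi(s,f)$. Then $\mu_v(\partial C)=1$ for $\pi$-almost every $C$.
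\end{prop}
\pf Treat the two types of vertices separately, and write $a=a_v$. Let $\bar Y=Y\cup\partial Y$ be the visual compactification. Fix a base point of $X$, and let $z_n(s,\zeta)$ be the image under $h_s$ of the point at distance $n|a|$ on the ray from the base point to $\zeta$.

Choose a dense sequence $(\varphi_j)$ in the unit ball of $C(\bar Y)$. The vectors $(2^{-j}\varphi_j(z_n))_j$ form a bounded sequence of $L^2$ functions with values in $\ell^2$. By weak compactness and Mazur's lemma, there are finitely supported probability vectors $(w_{k,n})_{n\geq k}$ such that $\sum_nw_{k,n}\delta_{z_n}$ converges almost everywhere, as $k\to\infty$, to a probability measure $\mu(s,\zeta)$ on $\bar Y$.

Now put $x_n=f(o+na)$ and $y_n=h_s(x_n)$. The sequence $d(x_n,h'_s(y_n))$ is tight, being the sequence of translates of an invariant function. Since $x_n\to\infty$ and $h'_s$ is bounded on bounded sets, $y_n\to\infty$ in probability.

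For each $R$, the diameters of the sets $h_s(B(x_n,R))$ also form a tight sequence. Two rays pointing to $f(v)$ stay at bounded distance, so $d(y_n,z_n(s,f(v)))$ is tight. It follows that $\varphi(y_n)-\varphi(z_n)\to0$ in probability for every $\varphi\in C(\bar Y)$. After passing to a subsequence, we obtain
\[\mu^k:=\sum_nw_{k,n}\delta_{y_n}\longrightarrow\mu_v\quad\text{almost everywhere},\]
and $\mu_v$ is carried by $\partial Y$. The $\mu^k$ are equivariant, hence so is $\mu$.

Let $\pi$ be as in the statement. Denote by $C_R$ the closure in $\bar Y$ of the closed $R$-neighbourhood of $C$, so that $C_R\cap\partial Y=\partial C$. By translation invariance, $\E\,\pi\{C:y_n\in C_R\}$ does not depend on $n$. As $C_R$ is closed, weak convergence and Fatou's lemma give
\[\E\int\mu_v(\partial C)\,d\pi(C)\ \geq\ \limsup_k\E\int\mu^k(C_R)\,d\pi(C)\ =\ \E\,\pi\{C:d(y_0,C)\leq R\}.\]
The last term tends to $1$ as $R\to\infty$.\eop

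\subsection{Two obstructions}

\begin{lem}\label{l:nofix}
No equivariant family of subsets of $\partial Y$ with one or two elements depends only on $s$.
\end{lem}
\pf The sum of the Busemann functions of these points is convex. Apply Proposition \ref{p:convex} to $Y$, $\Lambda$ and $B=\Gamma\backslash\Omega$: this sum is constant. Each of its terms is then affine, hence constant, which is absurd for a Busemann function.\eop

The second obstruction compares the two kinds of cones. The merging of sectors makes the action on chambers amenable, as in \cite{RS}. The branching of a fa\c cade is incompatible with this.

\begin{prop}\label{p:nochamber}
Let $\pi$ be an equivariant family of finite measures on the set of chambers of $\partial Y$, which depends only on $(s,f(v),f(-v))$. Then $\pi=0$.
\end{prop}
\pf Otherwise we may assume that $\pi$ is a probability measure. Fix $y\in Y$. For a chamber $\eta$, let $\omega_N(\eta)$ be the normalised area measure on the part of the sector from $y$ to $\eta$ which lies within distance $N$ of $y$. Two sectors pointing to the same chamber contain a common sector. Hence $\|\lambda\,\omega_N(\eta)-\omega_N(\lambda\eta)\|\to0$ in total variation, for all $\lambda\in\Lambda$ and all $\eta$.

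Push $\int\omega_N(\eta)\,d\pi(\eta)$ forward by $h'_s$ and then by $p_{f(v)}$. This gives a probability measure on $T_{f(v)}$ which depends only on $(s,f(v),f(-v))$. Write $f_v=(x_i)$. For $|i-j|=1$, let $\psi_N^{i,j}(s,f)$ be the mass of the component of $T_{f(v)}\setminus\{x_i\}$ containing $x_j$.

Let $q+1$ be the valency of $x_i$, and let $S$ be the strip between the walls $i-1$ and $i$. By Lemma \ref{l:lines},
\[\psi_N^{0,1}+\psi_N^{1,0}\geq1,\qquad \psi_N^{i,i-1}+q\,E\bigl(\psi_N^{i,i+1}\mid s,f|_S\bigr)\leq1,\]
where $E$ denotes conditional expectation.

Take weak-$*$ limits $\psi^{i,j}$ in $L^\infty(\Omega\times\F)$ along an ultrafilter. They satisfy the same inequalities. The functions $\psi_N^{i,j}$ are preserved by $t_{a_v}$, and their differences with their translates under any element of $\Gamma\times\Lambda$ tend to $0$ almost everywhere. So the limits are invariant, and depend only on $s$ by Theorem \ref{th:erg}. Reflection in the wall $i$ shows that $\psi^{i,i-1}=\psi^{i,i+1}$. The second inequality now says that every $\psi^{i,j}$ is at most $1/3$, which contradicts the first.\eop

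\subsection{The image of a vertex}

\begin{prop}\label{p:vertex}
The measure $\mu(s,\zeta)$ is the Dirac mass at a vertex $\phi_s(\zeta)$ of $\partial Y$. If we put $u_v=\phi_s(f(v))$, then $u_v$ and $u_{-v}$ are opposite.
\end{prop}
\pf Let $\bar\mu=\frac12(\mu_v+\mu_{-v})$. A point of $\partial Y$ which is not a vertex determines a chamber. So does an ordered pair of distinct non-opposite vertices, namely the first edge of the unique shortest path between them. By Proposition \ref{p:nochamber}, $\bar\mu$ is carried by vertices, and $\bar\mu\otimes\bar\mu$-almost every pair is equal or opposite.

Suppose that $\bar\mu$ is not carried by two points. Then pairwise opposite triples $(\eta_1,\eta_2,\eta_3)$ have positive measure for $\bar\mu^{\otimes3}$. The sum of the Busemann functions of two opposite points is bounded below. So the sum $b$ of the three Busemann functions is bounded below, and
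\[C=\{b\leq\inf b+1\}\]
is a non-empty closed convex set depending only on the triple.

Along a ray pointing to $\eta$, the Busemann function of $\eta_i$ has asymptotic slope $-1$ if $\eta=\eta_i$, and $+1$ if $\eta$ is opposite $\eta_i$. If $\eta$ is equal or opposite to each $\eta_i$, then $b$ has slope at least $1$, and $\eta\notin\partial C$. Therefore $\mu_v(\partial C)=0$ for almost every such triple. This contradicts Proposition \ref{p:limit}, applied to the law of $C$.

Let $E_v$ and $E_{-v}$ be the sets of atoms of $\mu_v$ and $\mu_{-v}$. Their union is one vertex or two opposite vertices. It remains to prove that they are disjoint. If they are not, we may assume that $E_{-v}\subset E_v$. We claim that $E_{-v}$ is then a function of $(s,f(v))$.

If $m_X$ is even, an element of $W$ exchanges $v$ and $-v$. The cardinalities of the two sets depend only on $s$, so they agree and $E_{-v}=E_v$. If $m_X=3$, then $m_Y=3$, and opposite vertices of $\partial Y$ have different types. The set of types occurring in $E_{-v}$ depends only on $s$, and it singles out $E_{-v}$ inside $E_v$. This proves the claim.

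Of course $E_{-v}$ is also a function of $(s,f(-v))$. Every half-plane has $v$ or $-v$ in its boundary at infinity. By Proposition \ref{p:half}, $E_{-v}$ depends only on $s$, contrary to Lemma \ref{l:nofix}.\eop

\subsection{The image of an apartment}

\begin{prop}\label{p:apartment}
We have $m_X=m_Y$. For almost every $(s,f)$ there is an apartment $F'$ of $Y$ such that $v\mapsto u_v$ is an isomorphism from $\partial\Sigma$ to $\partial F'$.
\end{prop}
\pf The vertices $u_v$ are unchanged when $f$ is composed with a translation. So the relation $u_v=u_w$, and the other relations among them considered below, depend only on $s$.

\smallskip
\textit{First step: the $u_v$ are distinct.} The equivalence relation $u_v=u_w$ on the vertices of $\partial\Sigma$ is invariant under the linear part of $W$. Suppose that a class contains $v\neq w$. Then $w\neq-v$, and the class is preserved by the reflections fixing $v$ and $w$. Their product is a non-trivial rotation, so the class meets every closed half-circle. Thus $u_v$ is determined by every half-plane. Proposition \ref{p:half} and Lemma \ref{l:nofix} give a contradiction.

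\smallskip
\textit{Second step: they lie in an apartment.} Fix $w$. Proposition \ref{p:limit}, applied in the direction $v$ to the set $C=P(u_w,u_{-w})$, shows that $u_v\in\partial C$. For $v\neq\pm w$, the vertex $u_v$ is therefore interior to a unique half-circle from $u_w$ to $u_{-w}$. Let $\epsilon_v$ be the corresponding end of $T_{u_w}$.

Suppose that three of these ends are distinct. Their median is a point of $T_{u_w}$, and defines a line from $u_w$ to $u_{-w}$. This line is equivariant and unchanged by translations. By Proposition \ref{p:limit}, every $u_v$ is one of its two endpoints, contrary to the first step.

So at most two ends occur, and the $2m_X$ vertices $u_v$ lie in the boundary of an apartment $F'$. Since $m_X\geq m_Y$, they are exactly the vertices of $\partial F'$, and $m_X=m_Y$.

\smallskip
\textit{Third step: the order is preserved.} Let $v,v'$ lie in the same open half-circle from $w$ to $-w$, and suppose that $\epsilon_v\neq\epsilon_{v'}$. Let $e^\pm$ be the ends of $f_w$, with $e^+$ on the side of $v$ and $v'$. The vertices $f(v)$ and $f(v')$ are determined by $(f(w),f(-w),e^+)$, and their images together with $u_{\pm w}$ determine $F'$. So $F'=G(s,f(w),f(-w),e^+)$ for some function $G$.

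Composing $f$ with a reflection fixing $w$, we also get $F'=G(s,f(w),f(-w),e^-)$. By Lemma \ref{l:lines} and Fubini's theorem, $G$ does not depend on its last variable. The counting measure on the chambers of $\partial F'$ then contradicts Proposition \ref{p:nochamber}.

It follows that, if $v$ and $v'$ are adjacent, no diameter of $\partial F'$ joining two vertices separates $u_v$ strictly from $u_{v'}$. These two vertices are distinct and not opposite, so they are adjacent.\eop

In particular $\phi_s$ sends almost every chamber to a chamber. For almost every $(s,\zeta)$, it induces a map, defined almost everywhere,
\[\phi_s:\partial T_\zeta\longrightarrow\partial T_{\phi_s(\zeta)}.\]
By Lemma \ref{l:lines}, almost every pair of ends has distinct images. Hence the measures $(\phi_s)_*\nu_x$ have no atoms.

\section{Construction of the isomorphism}\label{s:iso}

\subsection{On a fa\c cade}

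\begin{prop}\label{p:tree}
For almost every $(s,\zeta)$ there is a unique map $\beta_{s,\zeta}:T_\zeta\to T_{\phi_s(\zeta)}$ which multiplies distances by a positive constant and whose extension to the ends agrees almost everywhere with $\phi_s$. The constant depends only on $s$ and on the type of $\zeta$.
\end{prop}
\pf Write $T=T_\zeta$ and $T'=T_{\phi_s(\zeta)}$. Such a map must send a vertex $x$ to the median of the images of almost any three ends lying in distinct directions from $x$. This gives uniqueness, and will also give measurability and equivariance.

For a vertex $x\in T$, consider the points $y\in T'$ such that the ends of each component of $T'\setminus\{y\}$ have mass at most $1/2$ for $(\phi_s)_*\nu_x$. As this measure has no atoms, they form a non-empty compact segment. Let $b(x)$ be its midpoint.

Take $\zeta=f(v)$ and $f_v=(x_i)$, with ends $e^\pm$. Let $L'$ be the line of $T'$ oriented from $\phi_s(e^-)$ to $\phi_s(e^+)$, and let $z_i$ be the projection of $b(x_i)$ on $L'$. The distance $d(b(x_i),z_i)$ and the signed distance $z_j-z_i$ are invariant functions of $(s,f)$, and they are preserved by $t_{a_v}$. By Theorem \ref{th:erg} they depend only on $s$. The product of the reflections in two consecutive walls shifts the numbering by $2$. So there are numbers $R$ and $\kappa$, depending only on $s$, such that
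\begin{equation}\label{eq:tree}
d(b(x_{2i}),z_{2i})=R,\qquad z_{2j}-z_{2i}=\kappa\,d(x_{2i},x_{2j})\quad(i\leq j).
\end{equation}

We check that $\kappa>0$. Let $U_i$ be the set of ends beyond $x_i$, as seen from $x_0$. By martingale convergence, the image under $\phi_s$ of the normalised restriction of $\nu_{x_0}$ to $U_i$ tends to the Dirac mass at $\phi_s(e^+)$. This restriction is proportional to that of $\nu_{x_i}$, and $\nu_{x_i}(U_i)\geq2/3$. Any given half-tree containing $\phi_s(e^+)$ thus eventually has mass greater than $1/2$ for $(\phi_s)_*\nu_{x_i}$. So $b(x_i)\to\phi_s(e^+)$, and $\kappa>0$.

By Lemma \ref{l:lines}, the relations \eqref{eq:tree} hold for almost every line of $T$ with the same parity as $f_v$. Let $x$ be a vertex at an even number of edges from $x_0$. For an end $e$, let $g(e)$ be the point at distance $R$ from $b(x)$ towards $\phi_s(e)$. For almost every pair $e,e'$ in distinct directions from $x$, both $g(e)$ and $g(e')$ are the projection of $b(x)$ on the line joining $\phi_s(e)$ to $\phi_s(e')$. So $g$ is almost everywhere equal to a point $\beta(x)$.

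Any two such vertices lie on a set of lines of positive measure. By \eqref{eq:tree}, the map $\beta$ multiplies their distance by $\kappa$. A homothety between subsets of trees extends to their convex hulls, so $\beta$ extends to $T$. Finally $\beta(x_{2i})=z_{2i}\to\phi_s(e^+)$, which identifies its extension to the ends.\eop

\subsection{On an apartment}

Let $F'$ be the apartment given by Proposition \ref{p:apartment}. The map $v\mapsto u_v$ comes from a linear isometry $\theta$ between the vector planes of $\Sigma$ and $F'$. For each vertex $v$, put
\[\beta_v=\beta_{s,f(v)}\circ p_{f(v)}\circ f:\Sigma\longrightarrow T_{u_v}.\]
For almost every $(s,f)$, this is an affine map onto the line $p_{u_v}(F')$, and it respects the two sides of $v$.

\begin{prop}\label{p:flat}
For almost every $(s,f)$ there is a unique homothety $y_{s,f}:\Sigma\to F'$ such that $p_{u_v}\circ y_{s,f}=\beta_v$ for all $v$. Its ratio $\kappa(s)>0$ does not depend on $f$.
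\end{prop}
\pf For a chamber $\xi=\{v,v'\}$ of $\partial\Sigma$, there is a unique affine map $y_\xi:\Sigma\to F'$ satisfying the conditions at $v$ and $v'$. Its linear part is $\theta L_\xi$, where $L_\xi$ has $v$ and $v'$ as eigenvectors. The eigenvalues are the constants of Proposition \ref{p:tree}, so they are positive and depend only on $s$.

Let $\xi,\xi'$ be the two chambers containing $v$. The maps $y_\xi$ and $y_{\xi'}$ have the same projection to $T_{u_v}$, so
\[y_\xi(\sigma)-y_{\xi'}(\sigma)=\bigl(\delta(s,f)+l_s(\sigma-o)\bigr)\,\theta(v).\]
Here $\delta$ is a real invariant function, and $l_s$ is a linear form depending only on $s$. For $a\in A$ we have $\delta(s,ft_a)=\delta(s,f)+l_s(a)$. The finiteness of the invariant measure $\E$ forces $l_s(a)=0$. Theorem \ref{th:erg} then shows that $\delta$ depends only on $s$.

Composing $f$ with the reflection in $o+\R v$ exchanges $y_\xi(o)$ and $y_{\xi'}(o)$, and does not change the direction $u_v$. Hence $\delta=-\delta$, and $y_\xi=y_{\xi'}$.

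All the maps $y_\xi$ therefore coincide. The common linear map $L_\xi$ has $m\geq3$ eigendirections, so it is scalar.\eop

By uniqueness, the family $y_{s,f}$ is equivariant, and $y_{s,fg}=y_{s,f}\circ g$ for $g\in W$.

\subsection{Gluing}

\begin{prop}\label{p:glue}
There is an equivariant family of simplicial isomorphisms $\Phi_s:X\to Y$.
\end{prop}
\pf Let $H$ be a half-plane and $\sigma\in H$. Let $\pm v$ be the directions of the boundary wall, and let $v'$ be the neighbour of $v$ on the side of $H$. The point $y_{s,f}(\sigma)$ lies on the line of $P(u_v,u_{-v})$ which projects to $\beta_v(\sigma)$. This line is contained in $F'$ and is not parallel to $u_{v'}$. So $y_{s,f}(\sigma)$ is its only point which projects to $\beta_{v'}(\sigma)$.

This description involves only $s$, $f(\sigma)$, $f(v)$, $f(-v)$ and $f(v')$. Thus $y_{s,f}(\sigma)$ is determined by $H$. By Proposition \ref{p:half}, the restriction of $y_{s,f}$ to an alcove $c$ depends only on $s$ and $f(c)$.

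We obtain a map $\Phi_s$ on each closed alcove of $X$, such that $y_{s,f}=\Phi_s\circ f$ for almost every $f$. Any two alcoves lie in $f(\Sigma)$ for a set of $f$ of positive measure. Hence, for almost every $s$, these maps agree on intersections and define a map $\Phi_s:X\to Y$ which multiplies all distances by $\kappa(s)$. The family $(\Phi_s)$ is equivariant.

The image $\Phi_s(X)$ is closed and convex, and depends only on the class of $s$ in $\Gamma\backslash\Omega$. Apply Proposition \ref{p:convex}, for $Y$ and $\Lambda$, to the distance to this image. That distance is constant, hence zero, so $\Phi_s$ is onto.

Finally, in a thick building the $1$-skeleton is the set of points with no neighbourhood homeomorphic to a disc, and the vertices are its branch points. A bijective homothety is therefore simplicial.\eop

\section{Uniqueness of the construction}\label{s:unique}

\subsection{Families of automorphisms}

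\begin{lem}\label{l:icc}
Let a lattice $\Gamma$ of $X$ act on a standard finite measure space $B$, preserving the measure. If $g:B\to\Aut(X)$ satisfies $g_{\gamma s}=\gamma g_s\gamma^{-1}$, then $g_s=1$ almost everywhere.
\end{lem}
\pf We may assume that $\Gamma$ preserves types. The displacement function of $g_s$ is convex, hence constant by Proposition \ref{p:convex}. If the constant were positive, $X$ would split off a line \cite[II.6.8]{BH}. It would then carry a non-constant affine function, which Proposition \ref{p:convex} excludes.\eop

\subsection{The theorem}

\begin{thm}\label{th:main}
Let $X$ and $Y$ be thick, locally finite buildings, each of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. Let $\Gamma$ and $\Lambda$ be lattices of $X$ and $Y$, and let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$. There is a measurable family $(\Phi_s)_{s\in\Omega}$ of simplicial isomorphisms $X\to Y$, unique up to null sets, such that
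\[\Phi_{\gamma\lambda s}=\lambda\circ\Phi_s\circ\gamma^{-1}\qquad(\gamma\in\Gamma,\ \lambda\in\Lambda).\]
\end{thm}
\pf If $\Phi$ and $\Phi'$ are two such families, Lemma \ref{l:icc} applies to $\Phi_s^{-1}\Phi'_s$ on $\Lambda\backslash\Omega$. This proves uniqueness.

For existence, we may assume by symmetry that $m_X\geq m_Y$. The type-preserving subgroups $\Gamma_0$ and $\Lambda_0$ are normal and of finite index, and $\Omega$ is a coupling of them. Proposition \ref{p:glue} gives a family $\Phi$ which is equivariant under $\Gamma_0\times\Lambda_0$. For $(\gamma,\lambda)\in\Gamma\times\Lambda$, the family $s\mapsto\lambda^{-1}\Phi_{\gamma\lambda s}\gamma$ has the same property, by normality. So it equals $\Phi$.\eop

\section{Description of the measure equivalence class}\label{s:class}

\subsection{Arbitrary countable groups}

\begin{thm}\label{th:class}
Let $\Gamma$ be a lattice of a thick, locally finite building $X$ of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. A countable group $\Lambda$ is measure equivalent to $\Gamma$ if and only if there is a homomorphism $\rho:\Lambda\to\Aut(X)$ with finite kernel whose image is a lattice of $X$.

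Moreover, for every coupling $\Omega$ of $\Gamma$ and $\Lambda$, there are such a homomorphism $\rho$ and a map $\Theta:\Omega\to\Aut(X)$ with $\Theta(\gamma\lambda s)=\gamma\,\Theta(s)\,\rho(\lambda)^{-1}$.
\end{thm}
\pf The condition is sufficient. Indeed, two lattices of $X$ are measure equivalent, and a group is measure equivalent to its quotient by a finite normal subgroup.

Conversely, let $\Omega$ be a coupling. The quotient of $\Omega\times\Omega$ by the diagonal action of $\Lambda$ is a coupling of $\Gamma$ with itself. Theorem \ref{th:main} gives a $\Lambda$-invariant map $\Psi:\Omega^2\to\Aut(X)$ such that $\Psi(\gamma s,\gamma't)=\gamma\Psi(s,t)\gamma'^{-1}$.

Consider $\Psi(s,t)\Psi(t,u)\Psi(s,u)^{-1}$ on $\Omega^3$. It is invariant under the diagonal action of $\Lambda$, and under the actions of $\Gamma$ on $t$ and on $u$. The quotient by these three actions has finite measure, since $D_\Lambda\times D_\Gamma\times D_\Gamma$ is a fundamental domain. The action of $\Gamma$ on $s$ conjugates our map. By Lemma \ref{l:icc}, it is trivial.

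For a generic $u$, the map $\Theta=\Psi(\cdot,u)$ is therefore $\Gamma$-equivariant and satisfies $\Psi(s,t)=\Theta(s)\Theta(t)^{-1}$. The $\Lambda$-invariance of $\Psi$ shows that $\Theta(\lambda s)^{-1}\Theta(s)$ is almost everywhere equal to a constant $\rho(\lambda)$. This defines a homomorphism $\rho$, and gives the formula in the statement.

It remains to study the action of $\Lambda$ on $X$ through $\rho$. For alcoves $c,c'$, put
\[\Omega(c,c')=\{s:\Theta(s)c'=c\}.\]
The map $s\mapsto\Theta(s)c'$ is $\Gamma$-equivariant. Summing over representatives $c$ of the $\Gamma$-orbits, we get
\[\sum_c\frac{\vol\,\Omega(c,c')}{|\Gamma_c|}=\vol(D_\Gamma).\]
So some $\Omega(c,c')$ has finite positive measure. It is preserved by the stabiliser $\Lambda_{c'}$, which acts freely with a fundamental domain. Hence $\Lambda_{c'}$ is finite, and so is $\ker\rho$.

Symmetrically, summing over representatives $c'$ of the $\Lambda$-orbits, we have $\sum_{c'}\vol\,\Omega(c,c')/|\Lambda_{c'}|=\vol(D_\Lambda)$ for every $c$. Computing the double sum in both orders gives
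\[\vol(D_\Gamma)\sum_{c'}\frac1{|\Lambda_{c'}|}=\vol(D_\Lambda)\,\covol(\Gamma)<\infty.\]
Thus $\rho(\Lambda)$ is a lattice of $X$.\eop

\subsection{Consequences}

\begin{cor}
Lattices of $X$ and of $Y$ are measure equivalent if and only if $X$ and $Y$ are isomorphic. In particular, no lattice of an exotic building is measure equivalent to a lattice of a two-dimensional Bruhat--Tits building. Two cocompact lattices are measure equivalent if and only if they are quasi-isometric.
\end{cor}
\pf The first two assertions follow from Theorem \ref{th:main}. The last also uses the fact that quasi-isometric thick irreducible affine buildings of dimension two are homothetic \cite{KL,KW}.\eop

\begin{cor}
Suppose that $\Aut(X)$ is discrete. Then every countable group measure equivalent to a lattice $\Gamma$ of $X$ has a quotient by a finite normal subgroup which is commensurable with $\Gamma$.
\end{cor}
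\pf In this case $\Aut(X)$ has finite alcove stabilisers. Comparing covolumes shows that every lattice of $X$ has finite index in it. Apply Theorem \ref{th:class}.\eop

\rem Buildings with a discrete cocompact automorphism group exist, see \cite{Ra}. For them, the map $\Theta$ of Theorem \ref{th:class} takes countably many values. In the dictionary between couplings and orbit equivalences \cite{Fu2}, this is orbit equivalence superrigidity: a free ergodic probability-preserving action of any countable group which is stably orbit equivalent to such an action of $\Gamma$ is virtually conjugate to it.

\end{document}
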